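\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm{N}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Chebyshev's problem at prime arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P^+(n)$ be the greatest prime factor of $n$ and let $f$ be an irreducible cubic polynomial. We prove that, for all but boundedly many integers $h$, there are infinitely many primes $p$ with $P^+(f(p+h))>p^{1+\eta}$, where $\eta>0$ is absolute. For quadratic $f$ the same holds with any exponent below $19/20$. We also show that $P^+(n^2+1)>n^{1+\eta}$ for infinitely many $n$ with at most 2 prime factors, where Wu and Xi needed 11.
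\end{abstract}

\maketitle

\section{Introduction}

According to Schinzel's Hypothesis H, an irreducible polynomial $f\in\bZ[x]$ should be prime at infinitely many prime arguments, unless a local obstruction forbids it. No case of degree at least 2 is known. A classical substitute, going back to Chebyshev, is to show that the greatest prime factor $P^+(f(n))$ is often large. The natural threshold is $n$ itself, beyond which a residue class need not meet the range of summation.

For unrestricted arguments this threshold has been passed by a power. Hooley \cite{Ho1} did so for $n^2+1$; see \cite{DI1,GM} for larger exponents. Cubic polynomials were treated by Heath-Brown \cite{HB} and Ermoshin \cite{Er}, and all degrees very recently by Hu \cite{Hu} and Lee \cite{Le}.

For prime arguments the known exponents are below 1. For quadratic $f$, Wu and Xi \cite{WX} obtained $P^+(f(p))>p^{0.847}$ infinitely often, and Nath and Jha \cite{NJ} have exponents tending to 1 with the degree. Wu and Xi suggest that passing 1 in their theorem would call for strong progress towards the Elliott--Halberstam conjecture. As far as we know, no exponent above 1 has been reached for any polynomial. Our first theorem reaches one, unconditionally, for all but boundedly many translates of every irreducible cubic.

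\begin{theorem}\label{thm:cubic}
There are absolute constants $\eta>0$ and $K$ with the following property. Let $f\in\bZ[x]$ be an irreducible cubic. For all but at most $K$ integers $h$, there are infinitely many primes $p$ such that
\[P^+(f(p+h))>p^{1+\eta}.\]
\end{theorem}

For instance, there are $\asymp H^6$ irreducible cubics $f=x^3+a_1x^2+a_2x+a_3$ with $|a_i|\le H^i$, and they fall into $O(H^5)$ classes under translation. So all but $O(H^5)$ of them satisfy $P^+(f(p))>p^{1+\eta}$ infinitely often. In other degrees the method gives the following.

\begin{theorem}\label{thm:other}
Let $\eps>0$ and let $f\in\bZ[x]$ be irreducible. Put $\vartheta=\frac{19}{20}-\eps$ if $\deg f=2$, and $\vartheta=1-\eps$ if $\deg f\ge4$. For all but $O_\eps(1)$ integers $h$, there are infinitely many primes $p$ such that $P^+(f(p+h))>p^{\vartheta}$.
\end{theorem}

We cannot say which shifts, if any, are exceptional. In particular, Theorem \ref{thm:other} does not replace the exponent $0.847$ for a prescribed quadratic, and $P^+(p^2+1)>p^{1+\eta}$ remains open. For this polynomial Dartyge \cite{Da} passed the exponent 1 with almost prime arguments. Writing $P_r$ for an integer with at most $r$ prime factors, her result gives $P_{12}$, and Wu and Xi \cite{WX} obtained $P_{11}$. We reach the last case before the primes.

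\begin{theorem}\label{thm:P2}
There is $\eta>0$ such that, for large $X$, there are $\gg X/\log X$ integers $n\in(X,2X]$ with
\[n=P_2,\qquad P^+(n^2+1)>n^{1+\eta}.\]
\end{theorem}

All three proofs use the Chebyshev--Hooley method. At prime arguments its weak point is the Brun--Titchmarsh inequality, whose constant deteriorates as the modulus approaches $X$. For Theorems \ref{thm:cubic} and \ref{thm:other} we avoid that inequality. We give $n$ a Maynard--Tao weight \cite{May,Po} of very small level, under which many of $n-h_1,\dots,n-h_k$ are prime on average. We then show that the number of these primes rarely exceeds about $\frac{10}3$ times its mean. This acts as a Brun--Titchmarsh constant $\frac{10}3$ for moduli of every size. Second moments under such weights were used by Banks, Freiberg and Maynard \cite{BFM}, and the concentration of sieve majorants is related to the work of Friedlander and of Matom\"aki on almost primes in almost all short intervals; see \cite{Mat}.

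Prime factors very close to $X$ require in addition a power saving in Weyl sums for the roots of $f$. This is why the exponent stays below 1 in degree at least 4. In degree 2 we would need a constant below 3 in place of $\frac{10}3$.

Section \ref{sec:tools} collects the sieve weights and exponential sums that we need. Theorems \ref{thm:cubic} and \ref{thm:other} are proved in Section \ref{sec:primes}, and Theorem \ref{thm:P2} in Section \ref{sec:P2}. The appendix treats the cubic Weyl sums. No estimate from \cite{WX} is used.

\smallskip
\noindent{\bf Notation.} The letters $p,q$ denote primes, $\gamma$ is Euler's constant, $\ue(t)=\ue^{2\pi it}$, and $n\sim N$ means $N<n\le2N$. A bar denotes an inverse to the modulus in the denominator. We write $\rho(m)$ for the number of roots of $f$ modulo $m$, and $\sum_{\nu(m)}$ for a sum over these roots. Recall that $\rho(p^a)\ll_f1$ and $\sum_{p\le x}\rho(p)(\log p)/p=\log x+O_f(1)$. We fix a smooth $g\ge0$ supported in $[1,2]$, with Fourier transform satisfying $\widehat g(0)=1$. The number $X$ is large in terms of all fixed data.

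\section{Sieve weights and exponential sums}\label{sec:tools}

\subsection{Two classical sieves}
Let $\cP$ be a set of primes up to $z$, and let $\cD$ be the set of squarefree integers composed of them. Write $\mathbf 1_{(n,\cP)=1}$ for the indicator of the integers with no prime factor in $\cP$.

The fundamental lemma \cite[Lemma 6.3]{IK} provides, for $s\ge1$, functions $\beta^\pm(n)=\sum_{d\mid n}\beta_d^\pm$, with $|\beta^\pm_d|\le1$ supported on $d\in\cD$, $d\le z^s$, such that
\begin{equation}\label{eq:FL}
\beta^-(n)\le\mathbf 1_{(n,\cP)=1}\le\beta^+(n),\qquad
\sum_d\beta_d^\pm\varpi(d)=\{1+O(\ue^{-s})\}\prod_{p\in\cP}(1-\varpi(p))
\end{equation}
for every multiplicative $\varpi$ with $0\le\varpi(p)\le\min(3/p,1/2)$ on $\cP$.

A function is \emph{well-factorable of level $D$} if, whenever $D=D_0D_1$ with $D_0,D_1\ge1$, it is the convolution of two functions bounded by 1 and supported in $[1,D_0]$ and $[1,D_1]$. Let $F$ be the upper function of the linear sieve, so that $F(s)=2\ue^\gamma/s$ for $0<s\le3$. Since the lower function is at most 1,
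\begin{equation}\label{eq:intF}
\int_1^sF(t)\,\ud t\le s+1\qquad(s\ge1).
\end{equation}

\begin{lemma}[Iwaniec \cite{Iw2}]\label{lm:linear}
Let $\eps>0$, let $D$ be large and $2\le z\le D^{1/2}$. There is a sum $\lambda$ of $O_\eps(1)$ well-factorable functions of level $D$ such that
\[
\sum_{d\mid n,\ d\in\cD}\lambda(d)\ge\mathbf 1_{(n,\cP)=1},\qquad
\sum_{d\in\cD}\frac{\lambda(d)}d\le\Big\{F\Big(\frac{\log D}{\log z}\Big)+\eps\Big\}\prod_{p\in\cP}\Big(1-\frac1p\Big).
\]
\end{lemma}

\subsection{Correlation of two sieve weights}
Poisson summation gives
\begin{equation}\label{eq:Poisson}
\sum_{n\equiv a\ (\mathrm{mod}\ m)}g\Big(\frac nX\Big)=\frac Xm\sum_{h\in\bZ}\widehat g\Big(\frac{hX}m\Big)\ue\Big(\frac{ah}m\Big),
\end{equation}
where the terms with $|h|>mX^{\eps-1}$ are negligible. We have $\frac Xm\widehat g(\frac{hX}m)=\int g(\frac{um}X)\ue(-hu)\,\ud u$. If $m$ is a product of variables in dyadic ranges, Mellin inversion of $g$ therefore separates all the variables in this factor, at the cost $O(X/m)$.

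We quote an estimate of Deshouillers and Iwaniec \cite[Lemma 1]{DI2}. For a positive integer $\varrho$ and $|c(a,h)|\le1$,
\begin{multline}\label{eq:DI}
\sum_{v\le V}\sum_{\substack{b\le B\\(b\varrho,v)=1}}\bigg|\sum_{h\le H}\sum_{\substack{a\le A\\(a,v)=1}}c(a,h)\ue\Big(\frac{h\overline{\varrho ab}}v\Big)\bigg|
\ll(ABHV)^{1/2+\eps}\\
\times\Big\{(BV)^{1/2}+(A+H)^{1/4}\big[BV(H+\varrho A)(V+\varrho A^2)+\varrho A^2B^2H\big]^{1/4}\Big\}.
\end{multline}

\begin{lemma}\label{lm:pair}
For $0<\eps<\frac1{10}$ there is $\sigma=\sigma(\eps)>0$ as follows. Let $t\ne0$ be a fixed integer, let $r\le X^\sigma$ have no prime factor in $\cP$, and let $\lambda,\lambda'$ be well-factorable of level $X^{3/5-\eps}$. Then, uniformly in $n_0$,
\[
\sum_{\substack{d,v\in\cD\\(d,v)=1}}\lambda(d)\lambda'(v)\bigg(\sum_{\substack{n\equiv n_0\ (\mathrm{mod}\ r)\\ d\mid n,\ v\mid n-t}}g\Big(\frac nX\Big)-\frac X{rdv}\bigg)\ll X^{1-\sigma/2}.
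\]
\end{lemma}

\begin{proof}
Factor $\lambda$ with levels $X^{1/5}$ and $X^{2/5-\eps}$. Remove the coprimality of the two factors of $d$ by M\"obius inversion, so that $d=u^2ab$. The terms with $u>X^\sigma$ contribute $O(X^{1-\sigma+o(1)})$ by the divisor bound.

Fix $u\le X^\sigma$ and put $\varrho=ru^2$. Restrict $a,b,v$ to classes modulo $r$ and to dyadic ranges of sizes $A\le X^{1/5}$, $B\le X^{2/5-\eps}$, $V\le X^{3/5-\eps}$. The phase in \eqref{eq:Poisson} is $\ue(hn_0\overline{dv}/r)\ue(ht\overline{\varrho ab}/v)$, and its first factor now depends only on $h$. We may assume that $0<|ht|\le H=\varrho ABVX^{\sigma-1}$, and $H\le A$ if $\sigma$ is small. After separating the variables, \eqref{eq:DI} bounds the total by
\[
X^{1/2+O(\sigma)}\max_{A,B,V}\Big\{(BV)^{1/2}+\big(A^2BV(V+A^2)+A^4B^2\big)^{1/4}\Big\}\ll X^{1-\eps/2+O(\sigma)}.\qedhere
\]
\end{proof}

\subsection{Roots of congruences}
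The next lemma is a twisted form of Hooley's estimate \cite{Ho1}; compare \cite{Iw1,Da}.

\begin{lemma}\label{lm:Hooley}
Let $f=x^2+1$, let $r$ be squarefree and $k\ne0$. For any class $m_0$ modulo $E$,
\[
\sum_{\substack{m\le M,\ (m,r)=1\\ m\equiv m_0\ (\mathrm{mod}\ E)}}\ \sum_{\nu(m)}\ue\Big(\frac{k\nu\bar r}m\Big)\ll(Mr|k|)^\eps\Big(E(k,r)^{1/2}r^{1/2}M^{3/4}+\frac{|k|}r\Big).
\]
\end{lemma}

\begin{proof}
For $m>2$, the roots correspond to the representations $m=u^2+v^2$ with $(u,v)=1$ and $|u|<v$, through $\nu v\equiv u\pmod m$. By reciprocity,
\[
\frac{k\nu\bar r}m\equiv-\frac{ku\overline{(u^2+v^2)}}{vr}+O\Big(\frac{|k|}{rm}\Big)\pmod 1.
\]
Fix $v$, detect each possible class of $u$ modulo $E$ by additive characters, and complete the sum over $u$ modulo $vr$, subject to $(u^2+v^2,vr)=1$. The complete sum factors over $p^a\,\|\,vr$. If $p\mid v$, then $p^a\mid v^2$ and the factor is a Kloosterman sum. Otherwise $a=1$, and Weil's bound for rational functions applies. So the complete sum is $\ll(vr)^{1/2+\eps}(k,vr)^{1/2}$. Now sum over $v\le M^{1/2}$.
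\end{proof}

\begin{lemma}\label{lm:Weyl}
There is an absolute $c>0$ as follows. Let $f$ be $x^2+1$ or an irreducible cubic. Let $r$ be squarefree and divisible by every prime that divides the leading coefficient or the discriminant of $f$. Suppose that $r\mid E$, $(m_0,r)=1$ and $1\le|h|,E\le M^c$. If $\psi$ is smooth and supported in $[\frac12,4]$, with $\psi,\psi'\ll1$, then
\[
\sum_{m\equiv m_0\ (\mathrm{mod}\ E)}\psi\Big(\frac mM\Big)\sum_{\nu(m)}\ue\Big(\frac{h\nu\bar r}m\Big)\ll_fM^{1-c}.
\]
\end{lemma}

For $x^2+1$ this follows from Lemma \ref{lm:Hooley} by partial summation. We know of no published reference for the cubic case, and prove it in the appendix.

\section{Proof of Theorems \ref{thm:cubic} and \ref{thm:other}}\label{sec:primes}

\subsection{The weights}
Let $f$ be irreducible of degree at least 2. Let $h_1,\dots,h_k$ be distinct integers which are \emph{admissible}, that is, which miss a class modulo every prime. For a small $\delta>0$ put
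\[
w=\log\log\log X,\qquad W=\prod_{p\le w}p,\qquad R=X^\delta,\qquad B=\frac{\varphi(W)}W\log R,
\]
and choose $b$ with $(b-h_i,W)=1$ for all $i$. Since $f(h_i)\ne0$, a prime $p>w$ divides at most one of $n-h_1,\dots,n-h_k,f(n)$.

Let $\Phi\ne0$ be a symmetric function on $[0,\infty)^k$, supported on $\sum t_i\le1$, which is a finite sum of products of real, smooth, compactly supported functions of one variable. Define
\[
c_{\mathbf d}=\Phi\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_k}{\log R}\Big)\prod_i\mu(d_i),\qquad
\Theta(n)=\mathbf 1_{n\equiv b\ (\mathrm{mod}\ W)}\Big(\sum_{d_i\mid n-h_i}c_{\mathbf d}\Big)^2,
\]
and, for $0\le j<k$,
\[I_j=\int\big(\partial_1\cdots\partial_{k-j}\Phi(t_1,\dots,t_{k-j},0,\dots,0)\big)^2\,\ud t_1\cdots\ud t_{k-j}.\]

\begin{lemma}\label{lm:main}
Let $\varpi$ be multiplicative with $\varpi(p)=1/p+O(1/p^2)$ for $p>w$. Put
\[
T_j(m)=\sum_{\mathbf d,\mathbf e}c_{\mathbf d}c_{\mathbf e}\prod_i\varpi([d_i,e_i]),\qquad \Sigma(m)=\sum_{p\mid m,\ p>w}\frac1p,
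\]
where the $[d_i,e_i]$ are coprime to each other and to $mW$, and equal 1 for $j$ prescribed indices. Then, uniformly in $m$ and for some constant $C$,
\[T_j(m)=B^{j-k}\big\{I_j+o(1)+O(\ue^{C\Sigma(m)}-1)\big\}.\]
If $I_j>0$, then $T_j(m)\le\{I_j+o(1)\}B^{j-k}\ue^{C'\Sigma(m)}$ for some constant $C'$.
\end{lemma}

\begin{proof}
The case $m=1$, $\varpi(p)=1/p$ is \cite[Lemma 4.1]{Po}. Its proof writes the sum as a Fourier integral of an Euler product over $p>w$, with factors $1+O(1/p)$. The absolute value of the integrand has integral $O(B^{j-k})$. Changing $\varpi$ multiplies the product by $1+O(1/w)$, and deleting the factors with $p\mid m$ multiplies it by $1+O(\ue^{C\Sigma(m)}-1)$. The last assertion follows on enlarging $C$.
\end{proof}

Hence
\[Z:=\sum_ng\Big(\frac nX\Big)\Theta(n)=\{I_0+o(1)\}\frac X{WB^k}.\]
We write $\bE$ for the mean with respect to the probability weights $g(n/X)\Theta(n)/Z$. Let $Y=Y(n)$ be the number of primes among the $n-h_i$. If $n-h_i$ is prime, then only $d_i=1$ occurs in $\Theta(n)$. For $k\ge2$, the Bombieri--Vinogradov theorem and Lemma \ref{lm:main} with $\varpi=1/\varphi$ therefore give
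\begin{equation}\label{eq:EY}
\bE Y=y+o(1),\qquad y:=\delta kI_1/I_0.
\end{equation}

\subsection{Prime factors close to $X$}

\begin{lemma}\label{lm:window}
There are absolute constants $\eta_0\in(0,\frac1{12})$ and $C_0$ as follows. Let $f$ be $x^2+1$ or an irreducible cubic, let $\delta\le\eta_0$ and $X^{1-\eta_0}\le M\le X^{1+\eta_0}$. For large $X$, uniformly in $b$ and $M$,
\[\bE\,\#\{q\sim M:q\mid f(n)\}\le\frac{C_0}{\log X}.\]
\end{lemma}

\begin{proof}
Put $w_1=\log X/\sqrt{\log\log X}$ and $W_1=\prod_{p\le w_1}p=X^{o(1)}$. Take $\beta^+$ from \eqref{eq:FL}, with $s=1$, for the primes in $(w_1,X^{\eta_0}]$, and put $\chi(m)=\mathbf 1_{(m,W_1)=1}\beta^+(m)$. Fix a smooth $\psi\ge\mathbf 1_{[1,2]}$ supported in $[\frac12,4]$. The mean in question is at most
\[
\frac1Z\sum_m\psi\Big(\frac mM\Big)\chi(m)\sum_{\nu(m)}\ \sum_{n\equiv\nu\ (\mathrm{mod}\ m)}g\Big(\frac nX\Big)\Theta(n).
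\]
Expand $\Theta$. Each term restricts $n$ to a class $a$ to the modulus $r=W\prod[d_i,e_i]\le WR^2$, and is empty unless $r$ is squarefree and prime to $m$. In \eqref{eq:Poisson} the phase is $\ue(ha\bar m/r+h\nu\bar r/m)$, and we may assume $|h|\le X^{4\eta_0}$.

For $h\ne0$, write $\beta^+(m)=\sum_{d\mid m}\beta_d^+$ and split $m$ into classes modulo $E=rdW_1\le X^{4\eta_0}$. By Lemma \ref{lm:Weyl} these terms contribute $\ll X^{-c+O(\eta_0)}$, which is negligible if $\eta_0$ is small.

If $\chi(m)\neq0$ and $m\le 4M$, then $\Sigma(m)\ll\log X/(w_1\log w_1)=o(1)$. By Lemma \ref{lm:main}, the terms with $h=0$ contribute
\begin{equation}\label{eq:zero}
\{1+o(1)\}\sum_m\psi\Big(\frac mM\Big)\chi(m)\frac{\rho(m)}m\ll\frac1M\sum_{\Nm\fa\le4M}\chi(\Nm\fa),
\end{equation}
where $\fa$ runs over the ideals of the field defined by $f$. The number of ideals of norm at most $x$ is $\kappa_fx+O_f(x^{2/3})$. Use inclusion-exclusion, and then \eqref{eq:FL} with $1-\varpi(p)=\prod_{\fp\mid p}(1-1/\Nm\fp)$. This shows that \eqref{eq:zero} is
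\[\ll\kappa_f\prod_{\Nm\fp\le X^{\eta_0}}\Big(1-\frac1{\Nm\fp}\Big)=\frac{\ue^{-\gamma}+o(1)}{\eta_0\log X},\]
by Mertens' theorem for number fields. The implied constant is absolute.
\end{proof}

\subsection{An upper bound for the number of primes}
The next lemma takes the place of the Brun--Titchmarsh inequality.

\begin{lemma}\label{lm:Y}
Let $0<\eps<\frac1{10}$ and let $\delta$ be sufficiently small in terms of $\eps$. One can choose $k$ and $\Phi$, depending only on $\eps$ and $\delta$, so that $y\ge1$ and
\[\bE\max\big(Y-\tfrac{10}3y,\,0\big)\ll\eps^{1/2}y\]
for all admissible $h_1,\dots,h_k$ and large $X$. The implied constant is absolute.
\end{lemma}

\begin{proof}
We first choose $\Phi$, following \cite{May,BFM}. There are bounded, compactly supported $u\ge0$ on $[0,\infty)$ with $\int u^2=1$, $\int tu^2<1$ and $\int u$ arbitrarily large. Indeed, one may normalize a long truncation of $1/((1+At)\log(2+At))$, with $A$ a large constant. Suppose for the moment that
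\[(-1)^k\partial_1\cdots\partial_k\Phi=\mathbf 1_{\sum t_i\le1}\prod_iu(kt_i).\]
As $k\to\infty$, the law of large numbers gives $I_j=\{1+o(1)\}k^{-k-j}(\int u)^{2j}$ for $j\le2$. Approximating in $L^2$, we obtain $k$ and a permissible $\Phi$ such that
\begin{equation}\label{eq:choice}
0<I_0I_2\le(1+\eps)I_1^2
\end{equation}
and $y$ is as large as we wish in terms of $\eps$ and $\delta$.

Take $\lambda$ from Lemma \ref{lm:linear}, with $D=X^{3/5-\eps}$, $z=D^{1/2}$ and $\cP$ the primes in $(R,z]$. Put
\[U(n)=\sum_{d\mid n,\ d\in\cD}\lambda(d),\qquad \tau=\sum_{d\in\cD}\frac{\lambda(d)}d.\]
Then $U\ge0$ and $0\le\ue^{-\gamma}\tau\le(\frac{10}3+O(\eps))\delta$. Let $U_i=U(n-h_i)$ if $n-h_i$ has no prime factor up to $R$, and $U_i=0$ otherwise. Thus $U_i\ll_{\eps,\delta}1$ and $Y\le\sum_iU_i$. Put $s=\delta^{-1/2}$. We claim that, for any set $S$ of $j\in\{1,2\}$ indices,
\begin{equation}\label{eq:moments}
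\bE\prod_{i\in S}U_i=\{1+O(\ue^{-s})\}\frac{I_j}{I_0}(\ue^{-\gamma}\tau)^j+o(1),
\end{equation}
with an absolute implied constant.

On the left we may replace $\Theta$ by the weight $\Theta_S\ge0$ in which $d_i=1$ for $i\in S$. Let $m=m(n)$ be the product of the primes in $(w,R]$ that divide $\prod_{i\in S}(n-h_i)$. Take $\beta^\pm$ from \eqref{eq:FL} for the primes in $(w,R]$. The left side of \eqref{eq:moments} lies between the two quantities
\begin{equation}\label{eq:sandwich}
\frac1Z\sum_ng\Big(\frac nX\Big)\Theta_S(n)\beta^\pm(m)\prod_{i\in S}U(n-h_i).
\end{equation}
Here $\Theta_S(n)\beta^\pm(m)$ is a combination, with bounded coefficients, of the indicators of $X^{O(\sqrt\delta)}$ residue classes. Their moduli are at most $WR^{2+s}$ and are composed of primes up to $R$. For $j=1$ we evaluate the sum over each class by \eqref{eq:Poisson}. For $j=2$ we translate $n$ by some $h_i$, which alters $g(n/X)$ by $O(1/X)$, and use Lemma \ref{lm:pair}. Dropping the condition $(d,v)=1$ from $\sum\lambda(d)\lambda(v)/(dv)$ changes that sum by $o(1)$. Since $\delta$ is small in terms of $\eps$, we find that \eqref{eq:sandwich} equals
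\begin{equation}\label{eq:model}
\frac XZ\{\tau^j+o(1)\}\big\langle\Theta_S(n)\beta^\pm(m)\big\rangle+o(1),
\end{equation}
where $\langle\cdot\rangle$ is the uniform mean over $n$ modulo $\prod_{p\le R}p$.

Under this mean the primes $p\in(w,R]$ divide $m$ independently, with probabilities $j/p$. Given $m$, the mean of $\Theta_S$ is $T_j(m)/W$, with $\varpi(p)=1/(p-j)$. Lemma \ref{lm:main} and Mertens' theorem give
\[
\langle\Theta_S\mathbf 1_{m=1}\rangle=\{I_j+o(1)\}\frac{\ue^{-j\gamma}}{WB^k},\qquad
\langle\Theta_S(\beta^+-\beta^-)\rangle\le\frac{I_j+o(1)}{WB^{k-j}}\big\langle\ue^{C'\Sigma(m)}(\beta^+-\beta^-)\big\rangle.
\]
Weighting by $\ue^{C'\Sigma(m)}$ multiplies the total mass by $1+o(1)$, preserves independence, and changes the probabilities to $j/p+O(1/p^2)$. By \eqref{eq:FL}, the last mean is therefore $O(\ue^{-s}B^{-j})$, with an absolute constant. As $|\beta^\pm-\mathbf 1_{m=1}|\le\beta^+-\beta^-$, inserting these estimates in \eqref{eq:model} proves \eqref{eq:moments}.

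Now put $y^*=k\ue^{-\gamma}\tau I_1/I_0\le(\frac{10}3+O(\eps))y$. By \eqref{eq:choice} and \eqref{eq:moments},
\[
\bE\Big(\sum_iU_i-y^*\Big)^2\le O\big((\eps+\ue^{-s})y^2\big)+O_{\eps,\delta}(y),
\]
where the last term comes from $\sum_iU_i^2$. This is $O(\eps y^2)$ when $\delta$ is small and $y$ is large. The lemma follows from Cauchy's inequality.
\end{proof}

\subsection{Conclusion of Theorems \ref{thm:cubic} and \ref{thm:other}}
For Theorem \ref{thm:cubic}, let $\eta<\eta_0$ be a small absolute constant and $\vartheta=1+\eta$. For Theorem \ref{thm:other}, we may assume $\vartheta>\frac12$, and we put $\eta=(1-\vartheta)/2$. Apply Lemma \ref{lm:Y} with a new parameter $\eps$, small in terms of $\vartheta$, and with $\delta\le\min(\eps,\eta/3)$. This fixes $k$ independently of $f$.

Call $h$ exceptional if $P^+(f(p+h))\le p^\vartheta$ for all large $p$, and suppose that there are $k^2$ exceptional integers. For each $p\le k$ in turn, remove the least populated class modulo $p$. At least $k$ integers survive, so there are admissible exceptional $h_1,\dots,h_k$. For $n\sim X$ we then have
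\[Y(n)\ge1\quad\Longrightarrow\quad P^+(f(n))\le(3X)^\vartheta.\]
By \eqref{eq:EY} and $\log=\Lambda*1$,
\begin{equation}\label{eq:Cheb}
\deg f+o(1)=\frac1{y\log X}\sum_\ell\Lambda(\ell)\,\bE\big[Y\mathbf 1_{\ell\mid f(n)}\big]=H_1+H_2+H_3+H_4.
\end{equation}
Here $H_1$ contains the terms with $\ell\le X_0:=X^{1/2-3\delta}$, and $H_2$ the primes $\ell\in(X_0,X^{1-\eta}]$. The sum $H_3$ contains all powers of primes exceeding $X^{1-\eta}$, and $H_4$ the remaining prime powers.

We evaluate $H_1$ as in \eqref{eq:EY}. The moduli are at most $WR^2X_0\le X^{1/2-\delta/2}$, so the Bombieri--Vinogradov theorem applies. If $\ell$ is a power of $q>w$, Lemma \ref{lm:main} with $m=q$ shows that the main term of $\bE[Y\mathbf 1_{\ell\mid f(n)}]$ is $\{y+o(1)\}\rho(\ell)/\varphi(\ell)$. If $q\le w$, it is $O_f(yq/\ell)$, and these terms contribute $O_f(w/\log X)$. Hence
\[H_1\le\tfrac12+o(1).\]

For $X_0<q\le X^{1-\eta}$, formula \eqref{eq:Poisson} and Lemma \ref{lm:main} give $\bE\mathbf 1_{q\mid f(n)}=\{1+o(1)\}\rho(q)/q$. Only $q\le(3X)^\vartheta$ occur in $H_2$. We now use $Y\le\frac{10}3y+\max(Y-\frac{10}3y,0)$, together with $\sum_{q\mid f(n)}\log q\le\log|f(n)|$. Lemma \ref{lm:Y} yields
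\[H_2\le\tfrac{10}3\big(\min(\vartheta,1)-\tfrac12\big)+O(\eps^{1/2}\deg f).\]

For Theorem \ref{thm:other} we have $H_3=0$. For Theorem \ref{thm:cubic}, an integer $n$ contributes to $H_3$ only if $f(n)$ has a prime factor in $(X^{1-\eta},(3X)^{1+\eta}]$. By Lemma \ref{lm:window} this event has probability $O(\eta)$. Splitting $Y$ as before, we get
\[H_3\ll\eta+\eps^{1/2}\]
with an absolute constant.

An integer $n\sim X$ contributes to $H_4$ only if $q^a\mid f(n)$ for some $q\le X^{1-\eta}$, where $a\ge2$ is least with $q^a>X_0$. There are $\ll_f\sum_q(X/q^a+1)\ll X^{5/6}+X^{1-\eta}$ such $n$. Since $\Theta(n)\le X^{o(1)}$, we have $H_4=o(1)$.

For Theorem \ref{thm:cubic}, \eqref{eq:Cheb} now reads
\[3\le\tfrac12+\tfrac53+O(\eta+\eps^{1/2}),\]
which is false for small $\eta$ and $\eps$. The case $\deg f\ge4$ is the same. If $\deg f=2$, we obtain $2\le\frac12+\frac{10}3(\vartheta-\frac12)+O(\eps^{1/2})$, which is false for $\vartheta<\frac{19}{20}$ and small $\eps$. So there are fewer than $k^2$ exceptional integers, and both theorems follow. \qed

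\section{Dartyge's problem with two prime factors}\label{sec:P2}

Throughout this section $f=x^2+1$, $z=X^{1/12}$, and $\cP$ is the set of primes up to $z$. Put
\[
\zeta(\theta)=\begin{cases}1-\theta&\text{if }\theta\le\frac23,\\ (10-9\theta)/12&\text{if }\theta>\frac23.\end{cases}
\]
The following level of distribution stays positive as $\theta\to1$. The argument is modelled on Iwaniec's \cite{Iw1}.

\begin{lemma}\label{lm:level}
Let $\eps>0$ be small, let $L=X^\theta$ with $\frac13\le\theta\le1-\eps$, and let $\lambda$ be well-factorable of level $D=X^{\zeta(\theta)-2\eps}$. Then
\[
\sum_{q\sim L}\sum_{\nu(q)}\bigg|\sum_{d\in\cD}\lambda(d)\bigg(\sum_{\substack{n\equiv\nu\ (\mathrm{mod}\ q)\\ d\mid n}}g\Big(\frac nX\Big)-\frac X{dq}\bigg)\bigg|\ll X^{1-\eps/5}.
\]
\end{lemma}

\begin{proof}
If $D\le D_0:=X^{1-\eps}/L$, this is immediate from \eqref{eq:Poisson}. Otherwise $\theta>\frac23$, and we factor $\lambda$ with levels $D_0$ and $D_1=X^{(3\theta-2)/12-\eps}$. Restrict the two factors to $d_0\sim M\le D_0$ and $d_1\sim N\le D_1$, and put $H=LMNX^{\eps/2-1}\le NX^{-\eps/2}$. After \eqref{eq:Poisson} and separation of variables, it suffices to bound $XT/(LMN)$, where
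\[
T=\sum_{d_0\sim M}\sum_{\substack{m\sim L\\(m,d_0)=1}}\sum_{\nu(m)}\bigg|\sum_{\substack{d_1\sim N\\(d_1,m)=1}}\sum_{0<|h|\le H}c(d_0,d_1,h)\ue\Big(\frac{h\nu\overline{d_0d_1}}m\Big)\bigg|.
\]
Here $|c|\le1$, and $c$ vanishes unless $d_0d_1$ is squarefree.

Apply Cauchy's inequality and expand the square. The sum over $m$ and $\nu$ becomes that of Lemma \ref{lm:Hooley}, with
\[E=1,\qquad r=d_0[d_1,d_2],\qquad k=\frac{h_1d_2-h_2d_1}{(d_1,d_2)}\ll r.\]
At most $HNX^{o(1)}$ quadruples $(d_1,d_2,h_1,h_2)$ have $k=0$. For the others,
\[(k,r)\le(k,d_0)(d_1,d_2)(h_1,d_1)(h_2,d_2),\]
which is $X^{o(1)}$ on average, as one sees by summing first over $d_0$ and then over $h_1,h_2$. Consequently
\[
\Big(\frac T{LMN}\Big)^2\ll X^{o(1)}\Big(\frac HN+\frac{H^2M^{1/2}N}{L^{1/4}}\Big)\ll X^{o(1)}\Big(X^{-\eps/2}+\frac{D_0^{1/2}D_1^3}{L^{1/4}}\Big).
\]
The last fraction equals $X^{-7\eps/2}$, and the lemma follows.
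\end{proof}

We now prove Theorem \ref{thm:P2}. Let $\cN$ be the set of $P_2$ with no prime factor up to $z$. Since $\int_{1/12}^{1/2}\frac{\ud t}{t(1-t)}=\log11$, the Prime Number Theorem gives
\[
\sum_\ell\Lambda(\ell)\sum_{\substack{n\in\cN\\ \ell\mid n^2+1}}g\Big(\frac nX\Big)=\sum_{n\in\cN}g\Big(\frac nX\Big)\log(n^2+1)=\{2(1+\log11)+o(1)\}X.
\]
Fix a small $\eps<\eta_0$. The Bombieri--Vinogradov theorem also holds for products of two primes exceeding $z$; see \cite[Theorem 17.4]{IK}. So the terms with $\ell\le X^{1/2-\eps}$ contribute at most $\{\frac12(1+\log11)+o(1)\}X$. The remaining higher powers of primes up to $X^{1-\eps}$ contribute $o(X)$, as for $H_4$.

Next apply Lemma \ref{lm:window} with $k=1$, $h_1=0$, $\delta=\eta_0$ and a fixed $\Phi$ with $\Phi(0)=1$. Each $n\in\cN$ has $\Theta(n)=1$ for one reduced class $b$ modulo $W$, and $\varphi(W)X/(WB)\ll X/\log X$. Summing over $b$, we see that the powers of primes in $(X^{1-\eps},X^{1+\eps}]$ contribute $O(\eps X)$.

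For the primes in $(X^{1/2-\eps},X^{1-\eps}]$, we sift the sequence $g(n/X)\sum_{q\sim L,\,q\mid n^2+1}\log q$ by $\cP$, using Lemmas \ref{lm:linear} and \ref{lm:level}. When $z>D^{1/2}$ we sift only up to $D^{1/2}$, which gives a bound of the same form because $sF(s)$ is constant for $s\le3$. Summing over dyadic $L$, these primes contribute at most $\{\mathcal I+O(\eps)\}X$, where
\[
\mathcal I=12\ue^{-\gamma}\int_{1/2}^1F(12\zeta(\theta))\,\ud\theta=\ue^{-\gamma}\Big(\int_1^6F(s)\,\ud s+\frac13\int_1^4F(s)\,\ud s\Big)\le\frac{26}3\ue^{-\gamma}
\]
by \eqref{eq:intF}. Finally,
\[\tfrac{26}3\ue^{-\gamma}<4.87,\qquad\tfrac32(1+\log11)>5.09.\]
For small $\eps$, the powers of primes exceeding $X^{1+\eps}$ therefore contribute at least $X/10$. Each $n$ contributes $O(\log X)$, and Theorem \ref{thm:P2} follows with $\eta=\eps/2$. \qed

\appendix
\section{Weyl sums for cubic congruences}

We prove Lemma \ref{lm:Weyl} for cubic $f$. Hooley \cite{Ho2} related such sums to short Kloosterman-type sums along lines in the ring of integers, and Heath-Brown \cite{HB} estimated these when their modulus factors well. We let the direction of the line vary, so that almost every point lies on many lines with a well-factored modulus. The lattice counting is in the style of Greaves \cite{Gr}. We begin with a form of Heath-Brown's $q$-analogue of van der Corput's method.

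\begin{lemma}\label{lm:vdC}
Let $s_0$ be squarefree and prime to $s_1s_2$, where $s_1,s_2\le N$. Let $v_1$, $v_2$ and $u_p$ $(p\mid s_0)$ be bounded by $1$, with periods $s_1$, $s_2$ and $p$. Suppose that, outside at most three classes, $u_p(t)=\ue(G_p(t)/p)$, where $G_p$ is a rational function modulo $p$ of degree at most $3$ with a pole in $\overline{\mathbf F}_p$. Then, for any interval $I$ of length at most $N$,
\[
\sum_{t\in I}v_1(t)v_2(t)\prod_{p\mid s_0}u_p(t)\ll s_0^\eps N\Big\{\Big(\frac{s_1}N\Big)^{1/2}+\Big(\frac{s_2}N+\frac{s_0^{1/2}}N+\frac1{s_0^{1/2}}\Big)^{1/4}\Big\}.
\]
\end{lemma}

\begin{proof}
Apply van der Corput's inequality twice, with shifts $l_is_i$, $1\le l_i\le N/s_i$. This removes $v_1$ and $v_2$, and the diagonals give the terms involving $s_1$ and $s_2$. A non-empty set of fewer than $p$ poles is not invariant under a non-zero translation. So the second difference of $G_p$ still has a pole if $p$ is large and $p\nmid l_1l_2$. By completion and Weil's bound, the remaining sum is $\ll s_0^{1/2+\eps}(N/s_0+1)(s_0,l_1l_2)^{1/2}$. Now average over $l_1,l_2$.
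\end{proof}

\subsection{Reduction to a lattice}
We may assume that the leading coefficient $a$ of $f$ is positive. Let $\alpha/a$ be a root of $f$, and let $\cO$ be the ring of integers of $\mathbf K=\bQ(\alpha)$. Then $\alpha\in\cO$, and every prime dividing $[\cO:\bZ[\alpha]]$ divides $r$. For $(m,r)=1$, the roots $\nu$ modulo $m$ thus correspond to the ideals $\fa$ with $\cO/\fa\cong\bZ/m\bZ$, through $a\nu\equiv\alpha\pmod\fa$.

It suffices to treat one ideal class. Write $\fa=\xi\fc^{-1}$, where $\fc$ is a fixed integral ideal, $\xi\in\fc$ and $\Nm\xi>0$. Then $m=m(\xi):=\Nm\xi/\Nm\fc$ is an integral cubic form on $\fc$. The units of norm 1 act freely, properly and cocompactly on the surface $\Nm=1$ in $\mathbf K\otimes\bR$. A smooth partition of unity for this action turns our sum into
\[
S=\sum_{\xi\in\fc}\Psi(\xi/R)\,u(\xi),\qquad\text{where now }R=M^{1/3}.
\]
Here $\Psi$ is supported in a fixed compact subset of $\{\Nm>0\}$ and has bounded $C^1$ norm. We have $u(\xi)=\ue(h\nu\bar r/m)$ if $\cO/\fa$ is cyclic and $m\equiv m_0\pmod E$, and $u(\xi)=0$ otherwise.

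Let $J=\lfloor R^\sigma\rfloor$, with $\sigma$ a small absolute constant, and assume that $|h|,E\le J$. We shall prove
\begin{equation}\label{eq:goal}
S\ll R^3J^{-1/2}\log^2R+J^{O(1)}R^{3-1/48},
\end{equation}
which gives the lemma with $c=\sigma/7$.

\subsection{Covering by lines}
Fix a basis $e_1,e_2,e_3$ of $\fc$, and let $\omega$ run over $e_1+je_2$, $1\le j\le J$. Taking determinants in a basis of $\cO$, put
\[\Delta_\omega(\xi)=\det(\omega^2,\omega\xi,\xi^2)\in\bZ.\]
This is constant on each line $\xi+\bZ\omega$, is $O(J^3|\xi|^3)$, and vanishes only for $\xi\in\bZ\omega$.

For each prime $p\in(R^{5/8},4R^{5/8}]$ that splits completely in $\mathbf K$, fix two distinct ring homomorphisms $\pi_1,\pi_2:\cO\to\mathbf F_p$. The lattice
\[\Gamma(p,\omega)=\{\xi\in\fc:\pi_1(\xi)\pi_2(\omega)=\pi_2(\xi)\pi_1(\omega)\}\]
has index $p$ and contains $\omega$, and $p\mid\Delta_\omega(\xi)$ on it. It contains no other direction $\omega'$, since $0<|\Delta_\omega(\omega')|<p$.

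Let $\ell$ run over the products $p_1p_2$ of such primes with $p_1\le2R^{5/8}<p_2$, and put $\Gamma(\ell,\omega)=\Gamma(p_1,\omega)\cap\Gamma(p_2,\omega)$. Define
\[
A_\omega(\xi)=\#\{\ell:\xi\in\Gamma(\ell,\omega)\},\qquad A=\sum_\omega A_\omega,\qquad A_0=J\sum_\ell\frac1\ell\asymp\frac J{\log^2R}.
\]
Note that $A_\omega(\xi)\ll1$ if $\xi\notin\bZ\omega$ and $|\xi|\ll R$.

Take a cube centred at 0, of volume $V\asymp R^3$, that contains the support of $\Psi(\cdot/R)$. A sublattice of $\fc$ with index $n$ and successive minima $\lambda_i$ has
\[V/n+O\big(1+R/\lambda_1+R^2/(\lambda_1\lambda_2)\big)\]
points in this cube. We sum the error over two families.

For $\Gamma(\ell,\omega)$, let $\mathbf z$ be a shortest vector outside $\bZ\omega$, so that $|\mathbf z|\le\lambda_2\ll R^{5/8}$. Each $\mathbf z$ arises from $O(1)$ of the $O(R^{5/4})$ values of $\ell$. Hence $\sum_\ell|\mathbf z|^{-1}\ll R^{5/6}$, and the errors total $O(R^{17/6})$.

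For $\omega\ne\omega'$, the lattice $\Gamma(\ell,\omega)\cap\Gamma(\ell',\omega')$ has index $\ell\ell'$, so its shortest vector $\mathbf z$ is $O(R^{5/6})$. A multiple $n\omega'$ in this lattice has $\ell\mid n$, and similarly for $\omega$. Thus $\mathbf z\notin\bZ\omega\cup\bZ\omega'$, and $\mathbf z$ arises from $O(1)$ pairs $\ell,\ell'$. Hence $\sum_{\ell,\ell'}|\mathbf z|^{-2}\ll R^{5/6}$, and the errors again total $O(R^{17/6})$.

Let $\mathcal B$ consist of the points of the cube outside all the lines $\bZ\omega$. We have shown that
\[
\sum_{\mathcal B}A=A_0V+O(J^2R^{17/6}),\qquad\sum_{\mathcal B}A^2\le A_0^2V+O(JR^3+J^2R^{17/6}),
\]
the term $JR^3$ coming from $\omega=\omega'$. So $\sum_{\mathcal B}(A-A_0)^2\ll JR^3$. By Cauchy's inequality we may insert the factor $A/A_0$ in $S$, with an error bounded by the first term of \eqref{eq:goal}. The function $A_\omega$ is constant on lines of direction $\omega$. It therefore remains to prove, for each $\omega$, that
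\begin{equation}\label{eq:lines}
\sum_{\xi+\bZ\omega}\Big|\sum_t\Psi\Big(\frac{\xi+t\omega}R\Big)u(\xi+t\omega)\Big|\ll J^{O(1)}R^{3-1/48},
\end{equation}
where the sum is over the lines that meet the cube and for which $\Delta=\Delta_\omega(\xi)$ is a non-zero multiple of some $\ell=p_1p_2$.

\subsection{Exceptional lines}
Let $E_1=|hE\,\Nm\omega|$. Write $|\Delta|=k\Delta'$, where $\Delta'$ is the product of the primes $p\,\|\,\Delta$ with $p\nmid E_1$. We first discard the lines with $|\Delta|<R^2$ or $k>R^{1/8}$.

Represent the lines by $\xi=xe_2+ye_3$ with $x,y\ll JR$. Then $\Delta=\Delta(x,y)$ is an irreducible binary cubic form with coefficients $O(J^3)$. For each $x$, the inequality $|\Delta|<R^2$ has $O(R^{2/3})$ solutions $y$. Also, $O(J^2R^{2-1/48})$ pairs have $d=(x,y)>R^{1/48}$.

Suppose that $d\le R^{1/48}$ and $k>R^{1/8}$. Then $\Delta(x/d,y/d)$ has a divisor $k'$, with $R^{1/16}<k'\ll J^3R^3$, which is a squarefull number times a number composed of primes dividing $dE_1$. There are $O(Q^{1/2}R^\eps)$ such $k'\sim Q$. By the Nagell--Ore bound for roots of congruences, the primitive zeros of the form modulo $k'$ lie on $J^{O(1)}R^\eps$ lattices of index $k'$. Each of these has $O(1+(JR/d)^2/k')$ primitive points in our range. Summing over $k'$ and $d$ gives $\ll J^{O(1)}R^{2-1/32+\eps}$ pairs.

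Each line contributes $O(R)$ to \eqref{eq:lines}, so all these lines may be discarded.

\subsection{The phase on a line}
Fix a remaining line. Put $\xi_t=\xi+t\omega$, $m_t=m(\xi_t)$ and $r'=ar$, and consider the linear map
\[\phi_t:\bZ\oplus\fc^{-1}\to\cO,\qquad(b,\beta)\mapsto r'b-\beta\xi_t.\]
It is onto exactly when $\cO/\xi_t\fc^{-1}$ is cyclic and $(m_t,r')=1$. Whether it is onto modulo $p$ depends only on $t$ modulo $p$. It is onto modulo every $p\nmid r'\Delta$, because $\omega^2,\omega\xi_t,\xi_t^2$ is then a basis of $\cO/p\cO$, so that the ring $\cO/(p,\xi_t)$ has dimension at most 1.

Suppose that $\phi_t$ is onto, and solve $\phi_t(b,\beta)=\alpha$. Then $b\equiv\nu\bar r\pmod{m_t}$. The linear form
\[\kappa(x)=\Nm\fc\cdot\det(x\omega^2,\omega,\xi_t)\]
on $\mathbf K$ is independent of $t$ and integral on $\fc^{-1}$. It satisfies $m_t\kappa(x/\xi_t)=\det(x\omega^2,\omega\xi_t,\xi_t^2)$. Dividing $r'b=\beta\xi_t+\alpha$ by $\xi_t$ and applying $m_t\kappa$, we obtain
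\begin{equation}\label{eq:identity}
r'\Delta b=\kappa(\beta)m_t+P(t),\qquad P(t)=\det(\alpha\omega^2,\omega\xi_t,\xi_t^2).
\end{equation}
Here $P\in\bZ[t]$ has degree at most 2. On the support of $\Psi$ we have $P(t)\ll J^3R^3$ and $m_t\asymp R^3$. Hence
\[\ue\Big(\frac{h\nu\bar r}{m_t}\Big)=\ue\Big(\frac{h\kappa(\beta)}{r'\Delta}\Big)+O(J^4R^{-2}).\]

Since $b$ is determined modulo $m_t$, \eqref{eq:identity} shows that $\kappa(\beta)$ modulo $r'\Delta$ depends only on $t$. Let $n\mid r'\Delta$, and let $t'\equiv t\pmod n$ with $\phi_{t'}$ onto. Then $\phi_{t'}(b,\beta)\in\alpha+n\cO$, so there is a solution for $t'$ congruent to $(b,\beta)$ modulo $n$. Thus $\kappa(\beta)$ modulo $n$ depends only on $t$ modulo $n$. By the Chinese remainder theorem,
\[u(\xi_t)=\prod_{p\mid r'E\Delta}u_p(t)+O(J^4R^{-2})\]
on the support of $\Psi$, where $|u_p|\le1$ and $u_p$ is periodic modulo the $p$-part of $r'E\Delta$. For $p\mid\Delta'$ and $p\nmid m_t$, \eqref{eq:identity} allows us to take
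\[u_p(t)=\ue\big(c_pP(t)\overline{m_t}/p\big),\qquad p\nmid c_p.\]

We check that $P(t)/m_t$ has a pole modulo each $p\mid\Delta'$. As $p\nmid\Nm\omega$, the denominator has degree 3, so it is enough to show that $P\not\equiv0\pmod p$. Put $\theta=-\xi/\omega$, which is integral at $p$, and write $\alpha=P_0(\theta)$ with $P_0\in\bQ[t]$ of degree at most 2. Since $\theta=t-\xi_t/\omega$, we have $P=\Delta P_0$. If $P\equiv0\pmod p$, then $P_0$ is $p$-integral, because $p\,\|\,\Delta$. Now $\alpha$ generates $\cO$ locally at $p$, so $1,\theta,\theta^2$ would be a local basis. Its determinant $\pm\Delta/(\Nm\omega)^2$ is divisible by $p$, a contradiction.

\subsection{Conclusion}
Since $k\le R^{1/8}$, we have $p_1p_2\mid\Delta'$. The weight $\Psi(\xi_t/R)$ has bounded variation in $t$ and is supported on an interval of length $O(R)$. We apply Lemma \ref{lm:vdC} with $N\asymp R$ and
\[
s_1=r'Ekp_1\ll J^2R^{3/4},\qquad s_2=p_2\ll R^{5/8},\qquad R^{5/8}\ll s_0=\frac{\Delta'}{p_1p_2}\ll J^3R^{7/4}.
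\]
The sum over the line is $\ll J^{O(1)}R^{1-1/32+\eps}$, and there are $O(J^2R^2)$ lines. This proves \eqref{eq:lines}, hence \eqref{eq:goal} and Lemma \ref{lm:Weyl}. \qed

\end{document}
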